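\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\ev}{\mathsf e}
\newcommand{\od}{\mathsf o}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\sT}{\mathsf T}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Exponential decay and the correlation length for the disordered hard-core model on $\ZZ^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ayuso Ventura, Chiarini, Helmuth and Powell showed that the hard-core model on $\ZZ^2$ has a unique Gibbs measure when its activities are random and satisfy a moment condition. We prove that the influence of boundary conditions decays exponentially, for every non-constant i.i.d.\ law of the activities and also under bond percolation. For disorder of strength $\eps$ the correlation length is at most $\exp(C\eps^{-4/3})$. This is sharp, up to the value of $C$, for bounded activities with large mean.
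\end{abstract}

\maketitle

\section{Introduction}

In the \emph{hard-core model} on a graph, particles occupy an independent set $I$, sampled with probability proportional to $\prod_{v\in I}\lambda_v$. On $\ZZ^2$, a large constant activity makes the particles crystallize on one of the two sublattices~\cite{Do}. Ayuso Ventura, Chiarini, Helmuth and Powell~\cite{ACHP} proved that disorder removes this transition. If the $\lambda_v$ are i.i.d., non-constant, and have a finite moment of some order greater than two, then the Gibbs measure is almost surely unique. Their proof gives no rate. They ask for quantitative decay of correlations, and they leave open the case of bond percolation.

This paper answers both questions. Let $\mu^\tau_{\Lambda_n}$ be the hard-core measure on $\Lambda_n=[-n,n]^2\cap\ZZ^2$ with boundary condition $\tau$, and let $\EE$ average over the disorder. The \emph{correlation length} $\xi$ is the infimum of all $x>0$ such that
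\[
\EE\Big[\sup_{\tau,\tau'}\big|\mu^\tau_{\Lambda_n}(0\in I)-\mu^{\tau'}_{\Lambda_n}(0\in I)\big|\Big]\le 2e^{-n/x}\qquad\text{for all }n\ge0 .
\]
As in~\cite{ACHP}, a deleted site is treated as a site of activity zero.

\begin{theorem}\label{thm:perc}
Fix $\lambda>0$ and $p<1$. For the hard-core model with activity $\lambda$ on site or bond percolation on $\ZZ^2$ with parameter $p$, we have $\xi<\infty$. For site percolation and $\lambda$ sufficiently large,
\[
\xi=\exp\big(\Theta\big((1-p)^{-2/3}\big)\big)\qquad\text{as }p\uparrow1 .
\]
\end{theorem}

This follows from a general statement. Let the activities be i.i.d.\ with an arbitrary law on $[0,\infty)$. Independently, delete each edge of $\ZZ^2$ with probability $q\in[0,1]$. Choose $M\ge1$ with $\PP(\lambda_0>M)\le10^{-4}$, and set
\[
\eps^2:=\max\big\{\Var(\lambda_0\wedge M),\;q^4\big\}.
\]
Unless $q=0$ and $\lambda_0$ is constant, one can choose $M$ so that $\eps>0$.

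\begin{theorem}\label{thm:main}
There are an absolute constant $\lambda_*$, and constants $c,C>0$ depending only on $M$, with the following properties.
\begin{enumerate}
\item[(i)] If $\eps>0$, then $\xi\le\exp(C\eps^{-4/3})$. In particular, the Gibbs measure is almost surely unique.
\item[(ii)] If $q=0$, $\lambda_0\le M$ almost surely, $\EE\lambda_0\ge\lambda_*$ and $0<\eps\le c$, then $\xi\ge\exp(c\eps^{-4/3})$.
\end{enumerate}
\end{theorem}

The exponent $4/3$ was found by Ding and Wirth~\cite{DW} for the random-field Ising model, and has the following explanation. Bending an interface of length $\ell$ by an angle $\theta$ lengthens it by about $\theta^2\ell$. The disorder in the swept region contributes a free energy of about $\eps\sqrt\theta\,\ell$. Bending at $n$ scales with $\theta=n^{-1/2}$ therefore gains $\eps n^{3/4}$ per unit length, at bounded cost. This suggests that the boundary influence halves within $O(\eps^{-4/3})$ dyadic scales, which would give only a power law. We show that the cost of an interface falls faster than the influence does, so that the numbers of scales needed for successive halvings are essentially summable.

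Several ingredients come from earlier work. The disagreement representation is due to van den Berg and Steif~\cite{BS}. Surface tension was used to quantify the Aizenman--Wehr argument~\cite{AW} by Aizenman and Peled~\cite{AP}. Ding and Xia~\cite{DX} introduced the use of tortuosity, in the sense of Aizenman and Burchard~\cite{AB}. From Aizenman, Harel and Peled~\cite{AHP} we take the percolation formula for the surface tension, its estimate by explored cuts, and the use of disagreement circuits. The multiscale polygon is adapted from~\cite{DW}. The main additions are Lemma~\ref{lem:IM}, which remains effective when the influence is small and needs no Gaussian structure, Lemma~\ref{lem:rare}, and the count of scales in Section~\ref{sec:main}. Part (ii) adapts the Peierls argument of Ding and Zhuang~\cite{DZ}.

\subsection{Future Directions and Broader Context}
For the planar Ising model in a Gaussian field, exponential decay was proved in~\cite{DX,AHP}. The best bound on its rate that we know of is a correlation length of $\exp(\exp(O(\eps^{-2})))$, due to Bar-Nir~\cite{BN}. The scale $\exp(\Theta(\eps^{-4/3}))$ in~\cite{DW} is the one at which the influence drops below a fixed constant, and that paper asks whether it also governs the exponential rate. Theorem~\ref{thm:main} establishes such a bound for the hard-core model; the Ising model is not treated here. Quantitative results for general systems with Gaussian disorder are given in~\cite{DHP}, and another disordered particle system is studied in~\cite{JKK}.

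For bond percolation we obtain $\log\xi\le Cq^{-8/3}$, and we do not claim that this exponent is optimal. Also, part (ii) concerns $\xi$ as defined above, uniformly in $n$. It is not a statement about the limiting rate as $n\to\infty$.

\section{Preliminaries}

\subsection{Notation and basic definitions}
We write $\ev$ and $\od$ for the sets of even and odd vertices, $\Lambda_r(z)=z+\Lambda_r$, and $|\cdot|$ for the Euclidean norm. The \textbf{disorder} consists of the activities and the graph $G$ of retained edges. Its law is $\PP$, and $\|\cdot\|_a$ is the norm of $L^a(\PP)$. For finite $\Lambda$, the measure $\mu^\tau_\Lambda$ gives probability $\prod_{v\in I\cap\Lambda}\lambda_v/Z^\tau_\Lambda$ to each independent set $I$ of $G$ that agrees with $\tau$ outside $\Lambda$. Constants $c,C>0$ depend only on $M$ and may change from line to line.

A vertex $v$ is \textbf{good} if $\lambda_v\le M$. Call a self-avoiding path of $l$ steps in $\ZZ^2$ \textbf{poor} if fewer than $l/2$ of its vertices after the first are good. Then
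\begin{equation}\label{eq:poor}
\PP(\text{a poor path of $l$ steps starts at a given vertex})\le4^l2^l10^{-2l}\le e^{-2l}.
\end{equation}

\subsection{Disagreement percolation}
Put $\sigma_v=\one_{v\in I}$ for even $v$ and $\sigma_v=\one_{v\notin I}$ for odd $v$. In the variables $\sigma$, the measure $\mu^\tau_\Lambda$ satisfies the FKG lattice condition and is stochastically increasing in $\tau$; see~\cite{BS} and~\cite[Section 2.2]{ACHP}. Hence $\ev$ and $\od$ are the extremal boundary conditions, $\mu^\ev_\Lambda$ decreases with $\Lambda$, and $\mu^\od_\Lambda$ increases with $\Lambda$.

Let $(I,J)$ have law $\bP_\Lambda:=\mu^\ev_\Lambda\otimes\mu^\od_\Lambda$. The vertices of $(I\cap\ev)\cup(J\cap\od)$ are \textbf{active}; they include all of $\Lambda^c$. An edge is \textbf{open} if it is retained and both its ends are active. We write $A\lr B$ if an open path joins $A$ to $B$. We use the following facts.
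\begin{itemize}
\item The active set is stochastically decreasing in $\Lambda$. It is positively associated, also after conditioning on $(I,J)$ on any set of vertices.
\item Given everything else, a good vertex of $\Lambda$ is active with probability at most $M/(1+M)$.
\item The open edges are covariant under lattice translations and quarter turns. For an odd translation, exchange $I$ and $J$.
\end{itemize}
In particular, for sets $U_i\subset\Lambda$ and decreasing events $\mathcal D_i$,
\begin{equation}\label{eq:glue}
\bP_\Lambda\Big(\bigcap\mathcal D_i\Big)\ge\prod\bP_{U_i}(\mathcal D_i).
\end{equation}
If the $U_i$ are disjoint and non-adjacent, and $\mathcal I_i$ is an increasing event depending on the edges that meet $U_i$, then comparison with $\bP_{\bigcup U_i}$ gives
\begin{equation}\label{eq:prod}
\EE\bP_\Lambda\Big(\bigcap\mathcal I_i\Big)\le\prod\EE\bP_{U_i}(\mathcal I_i).
\end{equation}

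Let $A,B$ be disjoint, non-adjacent sets such that $\Omega=(A\cup B)^c$ is finite. For $s,s'\in\{\ev,\od\}$, let $Z^{ss'}$ be the partition function on $\Omega$ with boundary condition $s$ on $A$ and $s'$ on $B$. The \textbf{surface tension} is
\[
T(A,B):=\log\frac{Z^{\ev\ev}Z^{\od\od}}{Z^{\ev\od}Z^{\od\ev}} .
\]

\begin{lemma}\label{lem:swap}
We have $\mu^\ev_\Lambda(\sigma_v)-\mu^\od_\Lambda(\sigma_v)=\bP_\Lambda(v\lr\Lambda^c)$ and $T(A,B)=-\log\bP_\Omega(A\nlr B)$.
\end{lemma}
\begin{proof}
On each component of $I\triangle J$ in $G$, the pair $(I,J)$ agrees with $(\ev,\od)$ or with $(\od,\ev)$. The open edges are exactly the edges of components of the first kind. Exchanging $I$ and $J$ on a union of components preserves independence and the product of the weights.

If $v\in I\triangle J$ and its component avoids $\Lambda^c$, exchanging on that component changes the sign of $\sigma_v(I)-\sigma_v(J)$. This proves the first identity. Exchanging on all components that meet $B$ is a bijection from the pairs with boundary conditions $(\ev\ev,\od\od)$ and $A\nlr B$ to the pairs with boundary conditions $(\ev\od,\od\ev)$. This proves the second.
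\end{proof}

\subsection{The boundary influence}
Define
\[
X_v(r):=\one_{v\text{ good}}\,\bP_{\Lambda_r(v)}\big(v\lr\Lambda_r(v)^c\big),\qquad m_k:=\EE X_0(2^k).
\]
These are non-increasing in $r$ and $k$. Set $\bar m_0:=1$ and $\bar m_k:=\max\{m_k,2^{-5/4}\bar m_{k-1}\}$.

\begin{lemma}\label{lem:moment}
Let $\rho_k$ be the average of $X_v(2^k)$ over a square of $2^k\times2^k$ vertices. Then $\|\rho_k\|_4\le C\bar m_k$.
\end{lemma}
\begin{proof}
By monotonicity, $\rho_{k+j}$ is at most an average of $4^j$ copies of $\rho_k$, which split into boundedly many independent families. Rosenthal's inequality~\cite{Ro} says that $\EE(\sum Y_i)^4\le C(\sum\EE Y_i)^4+C\sum\EE Y_i^4$ for independent $Y_i\ge0$. It gives
\[
\|\rho_{k+j}\|_4\le C_1\big(m_k+2^{-3j/2}\|\rho_k\|_4\big).
\]
Fix $j$ with $C_12^{-j/4}\le\frac12$. Since $\bar m_k\le2^{5j/4}\bar m_{k+j}$, the ratios $u_k=\|\rho_k\|_4/\bar m_k$ satisfy $u_{k+j}\le C+u_k/2$. They are therefore bounded.
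\end{proof}

\begin{lemma}\label{lem:finite}
There are $c_*,k_*>0$ such that if $m_k\le c_*2^{-k}$ for some $k\ge k_*$, then $\xi\le C2^k$.
\end{lemma}
\begin{proof}
Let $r=2^k$ and $\pi=\EE\bP_{\Lambda_{4r}}(\Lambda_r\lr\Lambda_{4r}^c)$. Unless its first $r$ steps form a poor path, a self-avoiding crossing supplies $r/2$ good vertices of $\Lambda_{2r}$ connected to $\Lambda_{4r}^c$. By Markov's inequality and \eqref{eq:poor}, $\pi\le Crm_k+Cr^2e^{-2r}$, which we may make as small as we wish.

Let $n\ge6r$ and $l=\lfloor n/r\rfloor-5$. If $0\lr\Lambda_n^c$, there is a self-avoiding path of $l$ steps from $0$ in $r\ZZ^2$ all of whose points $z$ satisfy $\Lambda_r(z)\lr\Lambda_{4r}(z)^c$. At least $l/100$ of these points are congruent modulo $10r$. By \eqref{eq:prod}, $\EE\bP_{\Lambda_n}(0\lr\Lambda_n^c)\le4^l\pi^{l/100}\le e^{-l}$. Now apply Lemma~\ref{lem:swap}.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

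We prove Theorem~\ref{thm:main}(i) by comparing the influence with the surface tension at the same scale. The strategy is to show that:
\begin{itemize}
\item if the influence changes little over $n$ scales, the surface tension is at least a constant times $\eps n^{3/4}$ times the influence (Lemma~\ref{lem:IM});
\item the influence can fall only because of holes in the open set (Lemma~\ref{lem:holes});
\item holes make the surface tension fall faster than the influence, whether they are rare (Lemma~\ref{lem:rare}) or common (Lemma~\ref{lem:common}).
\end{itemize}

Set
\[
K:=\lceil C_0\eps^{-4/3}\rceil,\qquad b:=\lceil30\log_2K\rceil,\qquad Q:=8^K,
\]
where $C_0=C_0(M)$ is large. The constants $c,C$ do not depend on $C_0$. Since $\eps\le M$, we may take $K$ as large as we need, and $\eps\ge1/K$. Throughout this section and the next we assume, aiming at a contradiction, that
\begin{equation}\label{eq:assume}
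m_k\ge c_*2^{-k}\qquad\text{for }b\le k\le K .
\end{equation}

Define the truncated surface tension by
\[
\sT_r(z):=Q\wedge\Big(-\log\bP_{\Lambda_{4r}(z)}\big(\Lambda_r(z)\nlr\Lambda_{4r}(z)^c\big)\Big),\qquad t_k:=2^{-k}\|\sT_{2^k}(0)\|_2 .
\]
For $\ell=2^{k-2}$, a \textbf{hole} at scale $k$ is a path of the dual lattice in $[-4\ell,4\ell]^2$ that crosses no open edge and whose ends are at distance at least $\ell$. Let
\[
a_k:=\EE\bP_{\Lambda_{9\ell}}(\text{there is a hole at scale }k).
\]
Call $k$ \textbf{regular} if $m_k=\bar m_k$.

\begin{lemma}\label{lem:IM}
If $k\ge b$, $n\ge1$ and $k+20n\le K$, then $\eps n^{3/4}m_{k+20n}^2\le Ct_k\bar m_k$.
\end{lemma}

\begin{lemma}\label{lem:holes}
For $k\ge b$, we have $m_k-m_{k+1}\le Ca_k^{3/4}\bar m_k$.
\end{lemma}

\begin{lemma}\label{lem:rare}
There is an absolute constant $a_*>0$ with the following property. Suppose that $b\le k\le k'\le K$, that $k$ is regular, and that $a_j<a_*$ for $k\le j<k'$. Then all scales in $[k,k']$ are regular, and $m_{j+1}\ge2^{-1/2}m_j$ for $k\le j<k'$. If also $k'\ge k+10$, then
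\[
t_{k'}\le Ct_k\,(m_{k'}/m_k)^2+C2^{-k}.
\]
\end{lemma}

Call $k$ \textbf{porous} if $a_k\ge a_*$.

\begin{lemma}\label{lem:common}
Let $N\ge0$ and $h_0=0$, and let $h_1,\dots,h_N$ be porous scales with $h_i\ge h_{i-1}+b$. Then $t_k\le Ce^{-cN}\bar m_k$ for $h_N+b\le k\le K$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i) given Lemmas~\ref{lem:IM}--\ref{lem:common}]
At each irregular scale $\bar m$ drops by the factor $2^{-5/4}$, while $\bar m_K\ge c_*2^{-K}$. Hence at least $K/6$ scales in $[1,K]$ are regular. We now bound their number from above.

Put $h_0=0$, and let $h_{N+1}$ be the first porous scale in $[h_N+b,K]$. If there is none, put $h_{N+1}=K+1$ and stop. Suppose that $k\in[h_N+b+20,K]$ is regular. Lemmas~\ref{lem:IM} and~\ref{lem:common} at scale $k-20$ give
\[
\eps m_k^2\le Ce^{-cN}\bar m_{k-20}^2\le Ce^{-cN}m_k^2,
\]
so $N\le C\log K$. Thus all but $b+20$ of the regular scales lie in intervals $[h_N,h_{N+1})$ with $N\le C\log K$.

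Fix such an $N$. Let $k_0$ be the first regular scale in $[h_N+b,h_{N+1})$, if there is one. Put $k_1=k_0+b$ and $\mathcal J=[k_1+10,h_{N+1})$, and suppose that $\mathcal J$ is non-empty. Lemma~\ref{lem:rare} applies throughout $[k_0,h_{N+1})$. In particular,
\[
2^{k_1}m_{k_1}\ge2^{b/2}\,2^{k_0}m_{k_0}\ge c_*K^{15}.
\]
For $k\in\mathcal J$, write $y_k=m_k/m_{k_1}$. Lemma~\ref{lem:common} at $k_1$ and Lemma~\ref{lem:rare} on $[k_1,k]$ give
\begin{equation}\label{eq:ratio}
t_k/m_k\le Ce^{-cN}y_k+CK^{-15}/y_k .
\end{equation}

If $k$ is the first element of $\mathcal J$ with $y_k\le K^{-3}$, then $y_k\ge K^{-3}/2$, and so $t_k\le CK^{-3}m_k$. Were $k+20$ in $\mathcal J$, Lemma~\ref{lem:IM} would give $\eps\le CK^{-3}$, which is false. So at most $20$ elements of $\mathcal J$ have $y_k\le K^{-3}$.

The others lie in the intervals $\mathcal J_i=\{k\in\mathcal J:2^{-i-1}<y_k\le2^{-i}\}$ with $1\le2^i\le K^3$. If $|\mathcal J_i|>20n$, then Lemma~\ref{lem:IM} at the first element of $\mathcal J_i$, together with \eqref{eq:ratio}, gives
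\[
\eps n^{3/4}\le C2^{-i}e^{-cN}+CK^{-11}.
\]
Hence $|\mathcal J_i|\le C+C\eps^{-4/3}2^{-i}e^{-cN}$. Summing over $i$, the interval $[h_N,h_{N+1})$ has at most $C\log K+C\eps^{-4/3}e^{-cN}$ regular scales. Summing over $N$,
\[
K/6\le C(\log K)^2+C\eps^{-4/3}.
\]
This is false when $C_0$ is large. So \eqref{eq:assume} fails, and Lemma~\ref{lem:finite} gives $\xi\le C2^K$.

Finally, $\xi<\infty$ implies that the infinite-volume limits of $\mu^\ev_\Lambda$ and $\mu^\od_\Lambda$ almost surely have the same one-site marginals. Every Gibbs measure lies between these limits in the stochastic order, so there is only one.
\end{proof}

\section{Proofs of the main lemmas}

Let $\mathcal E$ be the event that no poor path with at least $K^3$ steps starts in $\Lambda_{2^{K+2}}$. By \eqref{eq:poor}, $\PP(\mathcal E^c)\le e^{-K^2}$.

\subsection{Fluctuations of the free energy}
\begin{proof}[Proof of Lemma~\ref{lem:IM}]
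Write $r=2^k$, $W=2^{k+20n-3}$, $m=m_{k+20n}$ and $\bar m=\bar m_k$. We consider sets $A,B$ at distance at least $r$ from each other, with $\Omega=(A\cup B)^c\subset\Lambda_{4W}$. On $\mathcal E$, making all good vertices of $\Omega$ inactive disconnects $A$ from $B$. Therefore
\begin{equation}\label{eq:crude}
0\le T(A,B)\le|\Omega|\log(1+M)\le Q\qquad\text{on }\mathcal E .
\end{equation}

\subsubsection*{Step 1: three sets}
Let $R\subset\Omega$ be at distance at least $r$ from $A\cup B$. Put
\[
\phi=\log\frac{Z^{\ev\ev}}{Z^{\od\od}},\qquad \bar T=\frac{T(A\cup R,B)+T(A,B\cup R)}2 .
\]
We claim that there is a random variable $U$, which like $\bar T$ depends only on the activities in $\Omega\setminus R$ and the edges meeting $\Omega\setminus R$, such that
\begin{equation}\label{eq:three}
T(A,B)+|\phi-U|\le\bar T .
\end{equation}

Let $H_B^s=\log(Z^{s\ev}/Z^{s\od})$ and $H_A^s=\log(Z^{\ev s}/Z^{\od s})$. Define $U_B^s$ as $H_B^s$ for the pair $(A\cup R,B)$, and $U_A^s$ as $H_A^s$ for the pair $(A,B\cup R)$.

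Fix a boundary condition on $A\cup R$, and consider the measure in which $B$ is vacant. Imposing $\ev$ on $B$ restricts it to an increasing event, and imposing $\od$ restricts it to a decreasing event. The ratio of the two resulting partition functions is therefore increasing in the boundary condition on $A\cup R$. Summing over the configurations in $R$ gives $U_B^\od\le H_B^s\le U_B^\ev$. Likewise, $U_A^\od\le H_A^s\le U_A^\ev$.

Let $U=\frac12(U_A^\ev+U_A^\od+U_B^\ev+U_B^\od)$. Since $2\bar T=U_A^\ev-U_A^\od+U_B^\ev-U_B^\od$, we obtain
\[
\phi+T(A,B)=H_A^\ev+H_B^\ev\le U+\bar T,\qquad \phi-T(A,B)=H_A^\od+H_B^\od\ge U-\bar T .
\]
This is \eqref{eq:three}.

\subsubsection*{Step 2: one vertex}
For even $v\in\Omega$, let $\omega_v$ consist of $\lambda_v$ and the states of the four edges at $v$. These variables are independent. Write $\EE_v$ and $\Cov_v$ for integration over $\omega_v$ alone, and put $X_v=\one_{v\text{ good}}\bP_\Omega(v\lr\Omega^c)$.

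Let $p_s$ be the probability that all $G$-neighbours of $v$ are vacant, under boundary condition $s$ and with $\lambda_v$ set to zero. Then $p_\ev\ge p_\od$, and
\[
\phi=\phi_0+\log\frac{1+\lambda_vp_\ev}{1+\lambda_vp_\od},\qquad \bP_\Omega(v\lr\Omega^c)=\frac{\lambda_v(p_\ev-p_\od)}{(1+\lambda_vp_\ev)(1+\lambda_vp_\od)},
\]
where $\phi_0$ does not depend on $\omega_v$. We choose $Y_v=Y(\omega_v)\in[0,M]$ with $\Var Y_v\le\eps^2$ such that, whenever $\phi$ is integrable in $\omega_v$,
\begin{equation}\label{eq:cov}
\Cov_v(\phi,Y_v)\ge c\eps^2\,\EE_vX_v,\qquad \Cov_v(\phi,g(Y_v))\ge0\quad\text{for non-decreasing }g .
\end{equation}

If $\eps^2=\Var(\lambda_0\wedge M)$, take $Y_v=\lambda_v\wedge M$. For fixed edges, $\phi$ is non-decreasing in $\lambda_v$, with derivative at least $(p_\ev-p_\od)/(1+M)^2$ on $[0,M]$. Also $X_v\le M(p_\ev-p_\od)$. Writing the covariance with an independent copy of $\lambda_v$ gives \eqref{eq:cov}.

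Otherwise $\eps^2=q^4$, and we let $Y_v$ indicate that $v$ is not isolated in $G$. Then $\phi=\phi_0$ when $Y_v=0$. The inequality $\log x\ge1-1/x$ gives $\phi-\phi_0\ge X_v$. Hence $\Cov_v(\phi,Y_v)=q^4\EE_v[\phi-\phi_0]\ge q^4\EE_vX_v$, and \eqref{eq:cov} follows.

\subsubsection*{Step 3: one region}
Consider a non-empty union of disjoint $r\times r$ squares, at distance more than $2r$ from $R^c$. Let $v_1,\dots,v_\nu$ be its even vertices. We show that
\begin{equation}\label{eq:gain}
\EE\big[|\phi-U|\one_{\mathcal E}\big]\ge c\eps\sqrt\nu\,m^2/\bar m .
\end{equation}

We have $X_v(8W)\le X_v\le X_v(r)$ for these vertices. So $V=\sum_iX_{v_i}$ satisfies $\EE V\ge\nu m$ and, by Lemma~\ref{lem:moment}, $\|V\|_2\le C\nu\bar m$. The event $\mathcal O=\{\bar T\le Q\}$ contains $\mathcal E$ by \eqref{eq:crude}. Neither $\mathcal O$ nor $U$ depends on the $\omega_{v_i}$. By \eqref{eq:three}, the variable $\psi=(\phi-U)\one_{\mathcal O}$ is bounded by $Q$.

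Let $S_i=\sum_{j\le i}(Y_{v_j}-\EE Y_{v_j})$, and let $S_i'$ be the corresponding sum over $j>i$ for an independent copy of the disorder. Let $g$ be truncation to $[-H,H]$, where $H=C_2\eps\sqrt\nu\,\bar m/m$ and $C_2$ is large. Note that $H\ge2M$. The martingale decomposition of the covariance reads
\[
\Cov\big(\psi,g(S_\nu)\big)=\sum_i\EE\Cov_{v_i}\big(\psi,g(S_i+S_i')\big).
\]
By \eqref{eq:cov}, every covariance on the right is non-negative. When $\mathcal O$ holds and $|S_{i-1}+S_i'|\le H/2$, the truncation has no effect, and the $i$th covariance is at least $c\eps^2\EE_{v_i}X_{v_i}$. These two conditions do not involve $\omega_{v_i}$.

Let $\mathcal G$ be the event that both conditions hold for all $i$. Kolmogorov's maximal inequality gives $\PP(\mathcal G^c)\le32(m/C_2\bar m)^2+e^{-K^2}$. Using \eqref{eq:assume}, for large $C_2$ we get
\[
2H\,\EE|\psi|\ge\Cov\big(\psi,g(S_\nu)\big)\ge c\eps^2\big(\EE V-\|V\|_2\,\PP(\mathcal G^c)^{1/2}\big)\ge c\eps^2\nu m .
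\]
Replacing $\mathcal O$ by $\mathcal E$ changes $\EE|\psi|$ by at most $Qe^{-K^2}$, which is negligible by \eqref{eq:assume}. This proves \eqref{eq:gain}.

\subsubsection*{Step 4: many regions}
Let $\theta=n^{-1/2}$ and $\ell_j=8^{-j}W$ for $0\le j<n$, so that $\ell_j\ge2^{17n}r$. Take fair signs $\eta_{j,i}$, $0\le i<8^j$, independent of each other and of the disorder. Define functions on $[0,W]$ by $f_0=0$ and
\[
f_{j+1}(x)=f_j(x)+\eta_{j,i}\,\theta\operatorname{dist}(x,\ell_j\ZZ)\qquad\text{for }x\in[i\ell_j,(i+1)\ell_j].
\]
Each $f_j$ is $\sqrt n$-Lipschitz and bounded by $4W/7$. The derivatives of the increments $f_{j+1}-f_j$ are orthogonal, so $\int(f_n')^2=n\theta^2W=W$. The graph of $f_n$, together with the left, bottom and right sides of $[0,W]\times[-W,0]$, thus forms a simple closed curve $\Gamma$ of length at most $5W$.

Let $R_{j,i}$ be the set of $(x,y)$ with $x$ in the middle half of $[i\ell_j,(i+1)\ell_j]$ and $|y-f_j(x)|\le\theta\ell_j/16$. For such points and every $j'>j$,
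\[
\eta_{j,i}\big(f_{j'}(x)-y\big)\ge\theta\ell_j\big(\tfrac14-\tfrac1{14}-\tfrac1{16}\big)\ge\theta\ell_j/9 .
\]
The function $f_{j'}(x)-y$ is $2\sqrt n$-Lipschitz. It follows that $R_{j,i}$ is at distance at least $\ell_j/(20n)>100r$ from $\Gamma$ and from all other regions of generation at least $j$. It lies inside $\Gamma$ if $\eta_{j,i}=1$, and outside otherwise. It also contains a union of squares as in Step 3 with $\nu\ge c\theta\ell_j^2$.

Start with $A=\emptyset$ and $B=\Lambda_{4W}^c$. Go through the regions in order of generation, adding the vertices of $R_{j,i}$ to $A$ if $\eta_{j,i}=1$ and to $B$ otherwise. Each region is determined by earlier signs. So for fixed disorder, \eqref{eq:three} says that each step increases the conditional mean of $T(A,B)$ by at least the corresponding $|\phi-U|$. By \eqref{eq:gain}, the final sets satisfy, on average over the signs,
\[
\EE\big[T(A,B)\one_{\mathcal E}\big]\ge c\eps\,\frac{m^2}{\bar m}\sum_{j<n}8^j\sqrt\theta\,\ell_j=c\eps\,\frac{m^2}{\bar m}\,n^{3/4}W .
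\]

Now cover $\Gamma$ by at most $CW/r$ squares $z+[-r,r]^2$ that meet it, with $z\in\ZZ^2$. Each $\Lambda_{4r}(z)$ lies in $\Omega$, and an open path from $A$ to $B$ joins some $\Lambda_r(z)$ to $\Lambda_{4r}(z)^c$. By Lemma~\ref{lem:swap}, \eqref{eq:glue} and \eqref{eq:crude}, we have $T(A,B)\one_{\mathcal E}\le\sum_z\sT_r(z)$. The expectation of this sum is at most $CWt_k$.
\end{proof}

\subsection{Holes and the loss of influence}
\begin{proof}[Proof of Lemma~\ref{lem:holes}]
Let $\ell=2^{k-2}$ and $v\in\Lambda_\ell$, and let $h$ be the $\bP_{\Lambda_{9\ell}}$-probability of a hole. By planar duality, if there is no hole then an open circuit in $\Lambda_{3\ell}\setminus\Lambda_{2\ell}$ surrounds $\Lambda_{2\ell}$. On such a circuit $I$ agrees with $\ev$ and $J$ agrees with $\od$.

If $I$ agrees with $\ev$ on some surrounding circuit in this annulus, condition on the outermost one. If not, condition on $I\setminus\Lambda_{2\ell}$. Monotonicity gives
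\[
\mu^\ev_{\Lambda_{9\ell}}(\sigma_v)\ge(1-h)\,\mu^\ev_{\Lambda_{3\ell}}(\sigma_v)+h\,\mu^\od_{\Lambda_{2\ell}}(\sigma_v).
\]
Hence $\mu^\ev_{\Lambda_{3\ell}}(\sigma_v)-\mu^\ev_{\Lambda_{9\ell}}(\sigma_v)\le h\,\bP_{\Lambda_{2\ell}}(v\lr\Lambda_{2\ell}^c)$. The same bound holds for $\mu^\od_{\Lambda_{9\ell}}(\sigma_v)-\mu^\od_{\Lambda_{3\ell}}(\sigma_v)$.

Since $\Lambda_\ell(v)\subset\Lambda_{2\ell}$, $\Lambda_{3\ell}\subset\Lambda_{4\ell}(v)$ and $\Lambda_{8\ell}(v)\subset\Lambda_{9\ell}$, we obtain $X_v(4\ell)-X_v(8\ell)\le2hX_v(\ell)$. Average over an $\ell\times\ell$ square. H\"older's inequality and Lemma~\ref{lem:moment} give
\[
m_k-m_{k+1}\le2\|h\|_{4/3}\|\rho_{k-2}\|_4\le Ca_k^{3/4}\bar m_k .\qedhere
\]
\end{proof}

We shall need holes with a prescribed direction. Let $u$ be a unit vector. By symmetry under quarter turns, with probability at least $a_k/2$ there is a hole whose ends differ by at least $\ell/\sqrt2$ in direction $u$. Round these ends to a grid of spacing $\ell/1000$. By the pigeonhole principle there are deterministic $w,w'\in[-4\ell,4\ell]^2$ with
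\begin{equation}\label{eq:dir}
(w'-w)\cdot u\ge\ell/2,\qquad\EE\bP_{\Lambda_{9\ell}}\big(\mathcal H(u)\big)\ge ca_k .
\end{equation}
Here $\mathcal H(u)$ is the event that some hole has its ends within $\ell/1000$ of $w$ and $w'$.

\subsection{Rare holes}
The idea is that a blocking curve can afford a long detour to use a hole. Holes of probability $a$ then reduce its cost by a fraction of order $a^{2/3}$. This is much more than the fraction $a^{3/4}$ of the influence that can be lost.

\begin{proof}[Proof of Lemma~\ref{lem:rare}]
All constants in this proof are absolute. If $j$ is regular and $a_j<a_*$, Lemma~\ref{lem:holes} gives $m_{j+1}\ge(1-Ca_j^{3/4})m_j\ge2^{-1/2}\bar m_j$ for small $a_*$. So $j+1$ is regular. This proves the first assertions, and also
\begin{equation}\label{eq:loss}
\log(m_k/m_{k'})\le C\sum_{k\le j<k'}a_j^{3/4}.
\end{equation}

\subsubsection*{Step 1: the cost of a blocking curve}
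Let $r=2^k$, and view edges as segments in the plane. A point of the plane is \emph{free} if it lies on no open cluster of $\ell^\infty$-diameter greater than $8r$. For $s\ge100r$, consider the event that $x,y\in\mathbb R^2$ are joined by a curve of free points staying within distance $s$ of the segment $[x,y]$. This event is decreasing. Let $d_s(x,y)$ be minus the logarithm of its $\bP_\Lambda$-probability, truncated at $Q$, where $\Lambda$ consists of the vertices within distance $2s$ of $[x,y]$. It depends only on the activities in $\Lambda$ and the edges meeting $\Lambda$.

By \eqref{eq:glue}, these costs are subadditive when curves are joined; truncation at the common level $Q$ preserves this. Define the non-increasing function
\[
F(s):=\max\Big\{\frac1r,\ \sup_{|x-y|\ge s}\frac{\|d_s(x,y)\|_2}{|x-y|}\Big\}.
\]
If $\Lambda_r(z)\nlr\Lambda_{4r}(z)^c$, then every point of $z+[-r,r]^2$ is free. Covering a segment by such squares gives the first inequality in
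\begin{equation}\label{eq:ends}
F(2^{k+7})\le Ct_k+1/r,\qquad t_{k'}\le CF(2^{k'-2}).
\end{equation}
For the second, join the corners of $[-2^{k'+1},2^{k'+1}]^2$ by four free curves with $s=2^{k'-2}$. They block every open path from $\Lambda_{2^{k'}}$ to $\Lambda_{2^{k'+2}}^c$.

\subsubsection*{Step 2: using the holes of one scale}
Let $0<a_j<a_*$, and put $n=\lceil a_j^{-2/3}\rceil$, $\ell=2^{j-2}$, $s=\ell/n^3$ and $S=n\ell$. We may assume that $n$ is large. We claim that if $s\ge100r$, then
\begin{equation}\label{eq:step}
F(S)\le\max\big\{1/r,\ (1-c/n)F(s)\big\}.
\end{equation}
By subdivision, it suffices to bound $\|d_S(x,y)\|_2$ when $|x-y|\in[S,2S]$. Let $u$ be the direction of $y-x$, take $w,w'$ from \eqref{eq:dir}, and put $f=F(s)$.

Consider the points $z\in20\ell\ZZ^2$ within distance $c_1\sqrt n\,\ell$ of the middle third of $[x,y]$, where $c_1$ is small. Their number is between $cn^{3/2}$ and $n^{3/2}$. Call $z$ \emph{useful} if the translate of $\mathcal H(u)$ by $z$ has $\bP_{\Lambda_{9\ell}(z)}$-probability at least $ca_j$. For a suitable $c$, \eqref{eq:dir} shows that the points are useful independently, each with probability at least $ca_j\ge cn^{-3/2}$. So the event $\mathcal U$ that some point is useful has $\PP(\mathcal U)\ge c$.

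The \emph{route} of $z$ consists of the segments $[x,z+w]$ and $[z+w',y]$, and the boundaries of the squares of side $\ell/100$ centred at $z+w$ and $z+w'$. Its length is at most
\[
|x-y|-\frac\ell2+\frac{4(c_1\sqrt n+6)^2\ell^2}{S}+\frac{8\ell}{100}\le|x-y|-\frac\ell4 .
\]
We also count $[x,y]$ as a route. Cut each route into pieces of length in $[s,2s]$, and define its \emph{price} as the sum of $d_s$ over the pieces.

A price has mean at most $f$ times the length of the route. It has at most $Cn^4$ summands, each of norm at most $2fs$ and each independent of all but boundedly many others. Its variance is therefore at most $Cf^2\ell^2/n^2$. Let $\Xi\ge0$ be the largest amount by which any price exceeds its mean. Then $\|\Xi\|_2\le Cn^{-1/4}f\ell$.

Suppose that every piece of the route of $z$ has its free curve, and that the hole at $z$ is present. The curves along each small square form a closed curve surrounding one end of the hole. This closed curve meets both the hole and the curve coming from $x$ or $y$. All points of a hole are free, so $x$ and $y$ are joined by a free curve.

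For useful $z$, the hole costs at most $C\log n$. This is at most $f\ell/20$, because $f\ell\ge\ell/r\ge n^3$. Using a useful route on $\mathcal U$ and the straight route otherwise, \eqref{eq:glue} gives
\[
d_S(x,y)\le f|x-y|-\tfrac15f\ell\,\one_{\mathcal U}+\Xi .
\]
Hence $\|d_S(x,y)\|_2\le f|x-y|-cf\ell+Cn^{-1/4}f\ell$, which proves \eqref{eq:step}.

\subsubsection*{Step 3: summing over scales}
If $F(2^{k'-2})=1/r$, we are done by \eqref{eq:ends}. Otherwise put
\[
\delta_i=\log\frac{F(2^i)}{F(2^{i+1})}\ge0\qquad\text{for }i\in\mathcal K:=[k+7,k'-3].
\]
For $j\in[k,k')$ with $a_j>0$, let $\mathcal W_j=\{i:|i-j|\le4\log_2\lceil a_j^{-2/3}\rceil\}$. If $i\in\mathcal W_j$, then $a_j\le C2^{-3|i-j|/8}$. So the $j$ with $\mathcal W_j\not\subset\mathcal K$ contribute at most $C$ to the sum in \eqref{eq:loss}.

For the other $j$, \eqref{eq:step} gives $a_j^{2/3}\le C\sum_{i\in\mathcal W_j}\delta_i$. Since also $a_j^{1/12}\le Ca_*^{1/24}2^{-|i-j|/64}$ for $i\in\mathcal W_j$, we get
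\[
\log\frac{m_k}{m_{k'}}\le C+Ca_*^{1/24}\sum_{i\in\mathcal K}\delta_i\sum_j2^{-|i-j|/64}\le C+\frac12\log\frac{F(2^{k+7})}{F(2^{k'-2})}
\]
when $a_*$ is small. Combining this with \eqref{eq:ends} completes the proof.
\end{proof}

\subsection{Common holes}
\begin{proof}[Proof of Lemma~\ref{lem:common}]
Let $r=2^k$ and $\Lambda=\Lambda_{4r}$. The \emph{span} of a path is the distance between its ends. In Steps 1 and 2, probabilities refer to $\EE\bP_\Lambda$.

\subsubsection*{Step 1: one porous scale}
Let $\ell=2^{h_i-2}$ with $1\le i\le N$. We show that the following holds except with probability $e^{-K^2}$. Every open path in $\Lambda_{3r}$ of span $\Delta\ge K^3\ell$ contains subpaths, overlapping at most in their ends, whose spans are at least $\ell/100$ and sum to at least $(1+c)\Delta$.

Let $s=D\ell$, where $D$ is a large integer constant. A \emph{straight run} is an open path with span in $[s,s+1]$ that stays within $\ell/100$ of the segment joining its ends. Suppose one starts in a given square of the grid $s\ZZ^2$. It then follows, within distance $\ell/50$, one of at most $CD^4$ deterministic segments.

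For each such segment, take $u$ perpendicular to it. Place translates of $\mathcal H(u)$ at spacing $30\ell$ along its middle half, with the midpoint of $w,w'$ within distance $1$ of the segment. Any one of these holes would block the run. By \eqref{eq:prod} and \eqref{eq:dir}, a straight run starts in the square with probability at most
\[
\delta:=CD^4(1-ca_*)^{cD}.
\]
This bound also holds with $\Lambda$ replaced by the box of radius $3s$ around a corner of the square. We fix $D$ so that $50\,\delta^{1/200}\le e^{-1}$.

Given an open path of span $\Delta\ge K^3\ell$, let $x_0$ be its start, and let $x_{j+1}$ be its first vertex after $x_j$ at distance at least $s$ from $x_j$. This gives $l$ steps whose spans sum to at least $\Delta-s$, so $l\ge\Delta/(2s)$. If $l\ge2\Delta/s$, we are done.

Otherwise, let $u$ be the direction from the start of the path to its end. For each integer $1\le a\le\Delta/(40s)$, select the step starting at the first $x_j$ with $(x_j-x_0)\cdot u\ge20as$. These starting points are at mutual distance at least $18s$.

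A step that is not a straight run can be split in two, with both spans at least $\ell/100$, so that the total span increases by $c\ell/D$. If at least half of the selected steps are of this kind, the spans sum to at least $\Delta-s+c\Delta/D^2$, as required.

In the remaining case, straight runs start in at least $l/200$ well-separated grid squares among those containing $x_0,\dots,x_l$. There are at most $C4^K25^l$ choices for the sequence of squares, and $2^l$ for the subset. By \eqref{eq:prod}, this case has probability at most
\[
\sum_{l\ge K^3/(2D)}C4^K50^l\delta^{l/200}\le e^{-K^2}.
\]

\subsubsection*{Step 2: all porous scales}
Call a vertex \emph{counted} if it is good and lies in $\Lambda_{3r}$. An open path from $\Lambda^c$ to $\Lambda_r$ contains a self-avoiding path in $\Lambda_{3r}$ of span at least $2r$. Since $2^b\ge K^{30}$, we can apply Step 1 at the scales $h_N,\dots,h_1$ in turn. We end with subpaths of span at least $K^3$, none of which is poor on $\mathcal E$.

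Let $\pi$ be the $\bP_\Lambda$-probability that some open path from $\Lambda^c$ to $\Lambda_r$ has fewer than $L:=(1+c)^Nr$ counted vertices. We have shown that $\EE\pi\le(N+1)e^{-K^2}$.

\subsubsection*{Step 3: cutting the open cluster}
Fix disorder with $\pi\le\frac12$. Let $\mathcal C_j$ be the set of vertices reached from $\Lambda^c$ by open paths with at most $j$ counted vertices, and let $\mathcal C_{-1}=\emptyset$. Explore $\mathcal C_j$ by revealing $(I,J)$ on $\mathcal C_j$, on all $G$-neighbours of $\mathcal C_{j-1}$, and on the uncounted $G$-neighbours of $\mathcal C_j$. Call this information $\mathcal F_j$.

Let $D_j$ be the number of active vertices among the unrevealed $G$-neighbours of $\mathcal C_j$. These active vertices are counted and lie in $\mathcal C_{j+1}\setminus\mathcal C_j$. Hence $\sum_j\bE_\Lambda D_j\le V:=\sum_{v\in\Lambda_{3r}}X_v(r)$, and there is $j<L$ with $\bE_\Lambda D_j\le V/L$.

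We have $1-x\ge e^{-(1+M)x}$ for $0\le x\le M/(1+M)$. So positive association gives
\[
\bP_\Lambda(D_j=0\mid\mathcal F_j)\ge\exp\big(-(1+M)\,\bE_\Lambda[D_j\mid\mathcal F_j]\big).
\]
The event $\{\mathcal C_j\cap\Lambda_r=\emptyset\}$ belongs to $\mathcal F_j$ and has probability at least $1-\pi$. If it occurs and $D_j=0$, then $\Lambda_r\nlr\Lambda^c$. Jensen's inequality, applied conditionally on this event, gives $\sT_r(0)\le2\pi+2(1+M)V/L$.

When $\pi>\frac12$ we use $\sT_r(0)\le Q$ instead. By Lemma~\ref{lem:moment},
\[
t_k\le CQ(\EE\pi)^{1/2}+\frac{C\|V\|_2}{rL}\le e^{-K^2/3}+C(1+c)^{-N}\bar m_k .
\]
The first term is negligible, since $N\le K$ and $\bar m_k\ge2^{-5K/4}$.
\end{proof}

\section{Proof of the lower bound}

We use the shift map for hard-core contours~\cite{Do,GK} and, following~\cite{DZ}, apply it to the disorder as well. Three published results are needed. Below, $\gamma_1$ and $\gamma_2$ are Talagrand's chaining functionals.
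\begin{enumerate}
\item[(a)] Let $(\Delta_a)_{a\in\mathcal T}$ be a finite process, and let $d_1,d_2$ be metrics with $\PP(|\Delta_a-\Delta_{a'}|\ge\sqrt u\,d_2(a,a')+u\,d_1(a,a'))\le2e^{-u}$ for all $u\ge0$ and $a\ne a'$. Then for $u\ge1$ and $a_0\in\mathcal T$, with probability at least $1-e^{-u}$,
\[
\max_a|\Delta_a-\Delta_{a_0}|\le C\big(\gamma_2(\mathcal T,d_2)+\gamma_1(\mathcal T,d_1)+\sqrt u\operatorname{diam}_{d_2}\mathcal T+u\operatorname{diam}_{d_1}\mathcal T\big)
\]
\cite[Theorem 3.5]{Di}.
\item[(b)] For a centred Gaussian process with canonical metric $d$, the functional $\gamma_2(\mathcal T,d)$ is at most a constant times the expected supremum~\cite{Ta}.
\item[(c)] Let $g_x$ be independent standard Gaussians, and let $\partial A$ denote the edge boundary of $A$. For $n\ge3$, the maximum of $|\sum_{x\in A}g_x|/|\partial A|$ over simply connected $A\subset\Lambda_n$ has mean at most $C(\log n)^{3/4}$. This follows from~\cite[Proposition 2.2]{DW}, and goes back to~\cite{LS,Ta}.
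\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Here $\eps^2=\Var\lambda_0$. Write $\bar\lambda=\EE\lambda_0$ and $\Lambda=\Lambda_n$, where $3\le n\le\exp(c\eps^{-4/3})$. We show that $\EE\mu^\ev_\Lambda(v\in I)\le1/20$ for every odd $v\in\Lambda$.

\subsubsection*{Step 1: contours}
Let $\mathcal A$ be the family of sets $A\subset\Lambda$ containing $v$ such that $A$ and $A^c$ are connected. Each $\partial A$ is dual to a circuit, so at most $e^{2l}$ sets have $|\partial A|=l$.

Let $\lambda^A$ be obtained by shifting the activities cyclically one step to the right within each maximal horizontal run of $A$. Let $A^-$ be the set of left ends of these runs. Put
\[
\Delta_A=\log Z^\ev_\Lambda(\lambda^A)-\log Z^\ev_\Lambda(\lambda).
\]

If $v\in I$, take the component of $v$ in the set of occupied odd vertices and their neighbours, and add the finite components of its complement. This gives $A\in\mathcal A$ whose inner vertex boundary is even and vacant, and whose outer vertex boundary is odd and vacant. Each horizontal or vertical run of $A$ begins and ends with an even vertex. There are thus $|A\cap\ev|-|A\cap\od|$ runs in each direction, and $|A^-|=|\partial A|/4$.

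Shift $I\cap A$ one step to the right. The vertices of $A^-$ are then vacant and have no occupied neighbour, so any subset of $A^-$ can be added. For fixed $A$ this map is injective, and the shifted particles keep their weights under $\lambda^A$. Therefore
\begin{equation}\label{eq:peierls}
\mu^\ev_\Lambda(v\in I)\le\sum_{\substack{A\in\mathcal A\\|A^-|=|\partial A|/4}}e^{\Delta_A}\prod_{x\in A^-}(1+\lambda^A_x)^{-1}.
\end{equation}

\subsubsection*{Step 2: increments}
The permutations defining $\lambda^A$ and $\lambda^{A'}$ differ at no more than $3|A\triangle A'|$ sites. Indeed, if they differ at $x$, then either $x$ or its left neighbour is in $A\triangle A'$, or $x$ is the common left end of two runs of different lengths. In the last case the site following the shorter run is in $A\triangle A'$, and it determines $x$.

Let $S$ be the set of original positions of the activities placed at these sites; it is the same for both permutations. Given the activities outside $S$, the fields $\lambda^A$ and $\lambda^{A'}$ have the same law. Moreover, $\log Z^\ev_\Lambda$ is $1$-Lipschitz in each activity. Bernstein's inequality for martingales thus gives the hypothesis of (a), with
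\[
d_2(A,A')=C\eps|A\triangle A'|^{1/2},\qquad d_1(A,A')=C\one_{A\ne A'} .
\]
We also have the deterministic bound
\begin{equation}\label{eq:lip}
|\Delta_A-\Delta_{A'}|\le2\sum_{x\in S}|\lambda_x-\bar\lambda| .
\end{equation}
These statements remain true for $A'=\emptyset$, where $\Delta_\emptyset=0$.

Note that $\EE e^{1000|\lambda_0-\bar\lambda|}\le1+C\eps$. So for any fixed $D$, once $\eps$ is small enough,
\begin{equation}\label{eq:chernoff}
\PP\Big(\sum_{x\in S}|\lambda_x-\bar\lambda|\ge P/8\Big)\le e^{-100P}\qquad\text{whenever }|S|\le DP .
\end{equation}

\subsubsection*{Step 3: chaining}
For dyadic $P\ge4$, let $\mathcal A_P$ consist of the $A\in\mathcal A$ with $P/2<|\partial A|\le P$. Fix a large constant $L$, and then a large constant $P_0$.

For $P\ge P_0$, we coarse-grain in the spirit of~\cite{FFS}. Record the square of the grid $L\ZZ^2$ visited by the circuit at every $L$th step. There are at most $e^{CP/L}$ records. Choose one set for each record, forming a family $\mathcal N_P\subset\mathcal A_P$. Two circuits with the same record are homotopic within distance $CL$ of either one. So each $A\in\mathcal A_P$ has a representative $A'\in\mathcal N_P$ with $|A\triangle A'|\le CLP$. For $P<P_0$ take $A'=\emptyset$, so that $|A\triangle A'|\le P_0P$.

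Apply (a) to $\mathcal T=\mathcal N_P\cup\{\emptyset\}$ with $u=\log P\le C\log n$. By (b) and (c), $\gamma_2(\mathcal T,d_2)\le C\eps P(\log n)^{3/4}$. Also $\gamma_1(\mathcal T,d_1)\le C\log|\mathcal T|$, and the $d_2$-diameter is at most $C\eps P$. With probability at least $1-1/P$,
\[
\max_{A'\in\mathcal N_P}|\Delta_{A'}|\le C\eps P(\log n)^{3/4}+CP/L+C\log P\le P/4 .
\]
The last inequality holds for $L$ and $P_0$ large and $c$ small.

Now use \eqref{eq:lip} and \eqref{eq:chernoff}, with a union bound over the at most $e^{3P}$ sets of $\mathcal A_P$, and sum over $P$. With probability at least $49/50$, every $A\in\mathcal A$ satisfies
\[
\Delta_A\le|\partial A|,\qquad\sum_{x\in A^-}|\lambda_x^A-\bar\lambda|\le|\partial A| .
\]
On this event, \eqref{eq:peierls} is at most $\sum_{l\ge4}e^{4l}(1+\bar\lambda)^{-l/4}\le1/50$, provided $\lambda_*$ is large. This proves $\EE\mu^\ev_\Lambda(v\in I)\le1/20$.

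With the parities exchanged, the same argument gives $\EE\mu^\od_\Lambda(0\in I)\le1/20$. Applying the first bound to the four neighbours of the origin,
\[
\EE\mu^\ev_\Lambda(0\notin I)\le\frac4{20}+\EE\frac1{1+\lambda_0}\le\frac14 .
\]
The expected boundary influence in $\Lambda_n$ therefore exceeds $1/2$, and so $\xi\ge n/\log4$. Taking $n$ maximal completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:perc}]
Apply Theorem~\ref{thm:main} with $M=\max\{\lambda,1\}$. For site percolation $\eps^2=\lambda^2p(1-p)$, and for bond percolation $\eps^2=(1-p)^4$. The case $p=0$ is trivial.
\end{proof}

\end{document}
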